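\documentclass[10pt,twoside]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{tr}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\grad}{grad}
\newcommand{\dbar}{\bar\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[Embedded minimal surfaces and small Dirac eigenvalues]
{Embedded minimal surfaces in $S^3$ and small Dirac eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct sequences of closed embedded minimal surfaces in the round
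$3$-sphere whose tangent planes converge to the planes orthogonal to a Killing
field. For the Hopf field the surfaces become equidistributed. We use other
Killing fields to prove that the first Dirac eigenvalue of an embedded minimal
surface can be arbitrarily small. This disproves the Dirac version of Yau's
first eigenvalue conjecture. With the associated family of flat connections we
show that an embedded minimal surface of genus $g\geq1$ has at most $2g-2$ Dirac
eigenvalues strictly between $0$ and $1$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}
What we expect of closed minimal surfaces in $S^3$ has largely been learned from
examples. In genus one these expectations have been replaced by a theory. The
immersed tori are described by spectral data through the work of Hitchin
\cite{Hi} and of Pinkall and Sterling \cite{PS}, and Brendle \cite{B1} proved
that the Clifford torus is the only embedded one.

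In higher genus there are the surfaces of Lawson \cite{L}, those of Karcher,
Pinkall and Sterling \cite{KPS}, and many later families, see for instance
\cite{KKMS}. Heller \cite{He} analysed the spin bundle and the associated family
of flat connections of Lawson's genus $2$ surface as a step towards a general
theory. Such a theory has to tell which properties of these spinorial data follow
from embeddedness alone.

The main candidate is a spectral gap. The coordinate functions of a minimal
surface $M\subset S^3$ are eigenfunctions of the Laplacian with eigenvalue $2$.
Yau \cite{Y} conjectured that this is the first positive eigenvalue $\lambda_1$
if $M$ is closed and embedded, and Choi and Wang \cite{CW} proved
$\lambda_1\geq1$. Likewise, the Killing spinors of $S^3$ give eigenspinors with
eigenvalues $\pm1$ of the Dirac operator $D$ of the induced spin structure, see
\cite{Ba}. The \emph{Dirac version of Yau's conjecture} says that $D$ has no
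eigenvalue in $(-1,1)$ if $M$ is closed and embedded. The question goes back to
Ginoux, see \cite[Remark 1.7]{Z}, and its analogy with Yau's conjecture was noted
in \cite{GHR}. It is Problem 1.5 in \cite{Z}. The statement holds in genus zero
and one, and the eigenvalue $0$ is excluded in every genus by Hijazi, Montiel and
Zhang \cite{HMZ}. Recently Ge and Yang \cite{GY} and Zhao \cite{Z} showed that
the Dirac version implies Yau's conjecture, and Zhao obtained a new proof of
Brendle's theorem from a Dirac estimate on tori.

We show that the Dirac version is false, and that not even an analogue of the
Choi--Wang estimate holds. For every open interval of the real line there are
closed embedded minimal surfaces in $S^3$ with arbitrarily many Dirac eigenvalues
in this interval (theorem \ref{main}). Yau's conjecture itself is not decided
here, but it cannot be proven in general by way of this Dirac estimate.

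The counterexamples are lifts of area minimizing one-sided surfaces in lens
spaces. The topology of one-sided surfaces in lens spaces was studied by Bredon
and Wood \cite{BW}. Lifting minimal surfaces from quotients of $S^3$ is a known
source of examples, see Pitts and Rubinstein \cite{PR}, and Ketover \cite{K} has
used sequences of lens spaces for this purpose. We let the lens spaces collapse
along a Killing field $Y$ and identify the limit of the minimizers. It is the
non-integrable plane field $Y^\perp$, which has spinors with small eigenvalues
wherever it twists slowly.

In section \ref{sec:spinors} we fix the notation for spinors and for the
associated family. The surfaces are constructed in section \ref{sec:surfaces},
where we determine the asymptotics of their area and their limit (theorem
\ref{limit}). If $Y$ is the Hopf field they become equidistributed in $S^3$.
Equidistribution of minimal hypersurfaces was proven for generic metrics by
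Marques, Neves and Song \cite{MNS}. We know of no earlier sequence of embedded
minimal surfaces with this property in the round $3$-sphere. In section
\ref{sec:spectrum} we compute the Dirac operator of the plane field and prove
theorem \ref{main}.

Section \ref{sec:family} shows how much of the conjecture survives. An embedded
minimal surface of genus $g\geq1$ has at most $2g-2$ Dirac eigenvalues in $(0,1)$
(theorem \ref{count}). The proof extends Zhao's argument for tori to all genera.
It also shows that the associated family has parallel sections only at
$\zeta=\pm1$ (theorem \ref{sym}).

\section{Minimal surfaces in $S^3$ and spinors}
\label{sec:spinors}
We follow \cite{Ba} and \cite[\S3.1]{Z} for spinors on hypersurfaces, and
\cite{Hi} and \cite[\S2]{He} for the associated family.

The spinor bundle of $S^3$ is a hermitian bundle of rank $2$ with a unitary
connection $\nabla$ and a skew hermitian Clifford multiplication $\gamma$, which
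we extend complex linearly. For a positive orthonormal frame $(e_1,e_2,e_3)$ we
write $\gamma_j=\gamma(e_j)$. Our conventions are $\gamma_j^2=-1$ and
$\gamma_1\gamma_2=\gamma_3$. In a spin frame covering $(e_1,e_2,e_3)$ the
connection is
\begin{equation}\label{spinconnection}
\nabla_X\psi=X(\psi)+\frac12\sum_{j<k}\langle\nabla_Xe_j,e_k\rangle\gamma_j\gamma_k\psi.
\end{equation}
The unitary connections $\nabla\pm\frac12\gamma$ are flat, hence trivial. Their
parallel sections are the Killing spinors.

For a spinor field $\psi$ on $S^3$ and a plane $P\subset T_xS^3$ with orthonormal
basis $e_1,e_2$ we set
\begin{equation}\label{DP}
\cD_P\psi=\gamma(e_1)\nabla_{e_1}\psi+\gamma(e_2)\nabla_{e_2}\psi.
\end{equation}
This does not depend on the basis or on an orientation of $P$, and it is
continuous in $(x,P)$.

Let $M\subset S^3$ be a closed connected embedded minimal surface of genus $g$,
with unit normal $\nu$ and shape operator $A=-\nabla\nu$. We use positive frames
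$(e_1,e_2,\nu)$ along $M$. The restriction $V\to M$ of the spinor bundle of $S^3$
is the spinor bundle of the induced spin structure. Its Clifford multiplication
is $\gamma(X)\gamma(\nu)$, and its spin connection is
\begin{equation}\label{gauss}
\nabla^M_X=\nabla_X-\tfrac12\gamma(AX)\gamma(\nu).
\end{equation}
The endomorphism $\gamma(\nu)$ is $\nabla^M$-parallel. It anticommutes with the
self-adjoint Dirac operator
$$D=\sum_{j=1}^2\gamma(e_j)\gamma(\nu)\nabla^M_{e_j},$$
so the spectrum of $D$ is symmetric about $0$. Eigenvalues are always counted
with complex multiplicity. Formula \eqref{DP} with $P=T_xM$ defines a second
operator $\cD$ on $V$.

\begin{Lem}\label{equivalent}
We have $\cD=\sum_j\gamma(e_j)\nabla^M_{e_j}=\gamma(\nu)D$. This operator is
unitarily equivalent to $D$ and anticommutes with $\gamma(\nu)$.
\end{Lem}
\begin{proof}
As $A$ is symmetric, $\sum_j\gamma(e_j)\gamma(Ae_j)=-\Tr A=0$. Together with
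\eqref{gauss} this gives the first equality. The second follows from
$\gamma(\nu)\gamma(e_j)\gamma(\nu)=\gamma(e_j)$. The endomorphism
$U=(1+\gamma(\nu))/\sqrt2$ is unitary with $U^2=\gamma(\nu)$ and $DU^{-1}=UD$.
Hence $UDU^{-1}=\gamma(\nu)D$.
\end{proof}

The rest of this section is needed only in section \ref{sec:family}. Split
$V=S^{-1}\oplus S$, where $\gamma(\nu)=i$ on $S^{-1}$ and $\gamma(\nu)=-i$ on
$S$, and write sections as $f=a+b$ accordingly. The operator $\cD$ interchanges
the two summands. The vector $Z=e_1+ie_2$ is of type $(0,1)$. The Clifford
relations show that $\frac12\gamma(Z)$ vanishes on $S$ and maps $S^{-1}$
isometrically onto $S$, and that $-\frac12\gamma(\bar Z)$ vanishes on $S^{-1}$
and is the inverse of this isometry on $S$. In particular $S$ is a square root of
the canonical bundle $K$, and $\deg S=g-1$. We equip $S^{-1}$ with the
holomorphic structure $\dbar=(\nabla^M)^{0,1}$, and we measure a $(0,1)$-form
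$\eta$ by $|\eta|=|\eta(Z)|$.

Since $A$ is trace free, $AZ$ is a multiple of $\bar Z$. Therefore
$$(Q^*b)(Z)=\tfrac i2\gamma(AZ)b$$
defines a bundle map $Q^*\colon S\to\bar KS^{-1}$. Up to a constant it is the
adjoint of the Hopf differential. For $g\geq1$ it vanishes only at the finitely
many umbilics.

The associated family of flat connections on $V$ is
$$\nabla^\zeta_X=\nabla_X+\tfrac12\zeta^{-1}\gamma(X^{1,0})+\tfrac12\zeta\gamma(X^{0,1}),
\qquad\zeta\in\C^*.$$
At the Sym points $\zeta=\pm1$ these are the trivial connections
$\nabla\pm\frac12\gamma$.

\begin{Lem}\label{components}
Every section $f=a+b$ of $V$ satisfies
\begin{equation}\label{01part}
|\nabla^\zeta_Zf|^2=|\dbar a-Q^*b|^2+|\cD b-\zeta a|^2.
\end{equation}
If $\nabla^\zeta f=0$, then
\begin{equation}\label{parallel}
\dbar a=Q^*b,\qquad\cD b=\zeta a,\qquad\cD a=\zeta^{-1}b.
\end{equation}
\end{Lem}
\begin{proof}
By \eqref{gauss} the $S^{-1}$-component of $\nabla^\zeta_Zf$ is
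$(\dbar a-Q^*b)(Z)$, and its $S$-component is
$\nabla^M_Zb+\frac12\zeta\gamma(Z)a$. Lemma \ref{equivalent} gives
$\cD=\frac12\gamma(\bar Z)\nabla^M_Z+\frac12\gamma(Z)\nabla^M_{\bar Z}$. Thus the
isometry $\frac12\gamma(\bar Z)$ maps the $S$-component to $\cD b-\zeta a$. This
proves \eqref{01part} and the first two equations in \eqref{parallel}. In the
same way $\frac12\gamma(Z)$ maps the $S^{-1}$-component of
$\nabla^\zeta_{\bar Z}f$ to $\cD a-\zeta^{-1}b$.
\end{proof}

\section{The surfaces $M_N$}
\label{sec:surfaces}
Fix coprime odd integers $p\geq q\geq1$. We consider the circle action
$$s\cdot(z,w)=(e^{ips}z,e^{iqs}w)$$
on $S^3\subset\C^2$, its Killing field $Y$, and the unit field $\nu_0=Y/|Y|$.
In the coordinates $z=e^{i\theta_1}\cos t$, $w=e^{i\theta_2}\sin t$ the metric is
$dt^2+\cos^2t\,d\theta_1^2+\sin^2t\,d\theta_2^2$, and
$$|Y|^2=p^2\cos^2t+q^2\sin^2t.$$
The limit of our surfaces is described by the measure
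\begin{equation}\label{mu}
d\mu=\frac{d\vol}{\pi|Y|}=\frac1\pi\,m(t)\,dt\,d\theta_1\,d\theta_2,
\qquad m(t)=\frac{\sin t\cos t}{|Y|}.
\end{equation}
Since $\int_0^{\pi/2}m\,dt=1/(p+q)$, its total mass is $4\pi/(p+q)$. Throughout,
$N$ runs through the positive integers coprime to $pq$, and $C$ denotes constants
which depend only on $p$ and $q$.

\subsection{Construction}
Let $\sigma$ be the action of $s=\pi/N$. As $2N$ is coprime to $p$ and $q$, it
generates a free action of $\Z_{2N}$ on $S^3$. We call a set $E\subset S^3$ of
finite perimeter \emph{admissible} if $\sigma(E)=S^3\setminus E$ up to a null
set. We first exhibit admissible sets of small perimeter.

\begin{Lem}\label{upper}
There is an admissible set $E$ with $\Per(E)\leq N\mu(S^3)+C\sqrt N$.
\end{Lem}
\begin{proof}
The functions
$$\alpha(t)=\frac{p\cos^2t}{|Y|^2},\qquad\beta(t)=\frac{q\sin^2t}{|Y|^2}$$
are smooth on $[0,\frac\pi2]$ and satisfy
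$$p\alpha+q\beta=1,\qquad
\frac{\alpha^2}{\cos^2t}+\frac{\beta^2}{\sin^2t}=\frac1{|Y|^2}.$$
Divide $[0,\frac\pi2]$ into $n=\lceil\sqrt N\rceil$ intervals $I_j$ of equal
length. The line $pk+ql=N$ contains the points $N(\alpha(t),\beta(t))$. It also
contains integer points, and consecutive ones differ by $(q,-p)$. So we can
choose integers $k_j,l_j$ with
$$pk_j+ql_j=N,\qquad
|k_j-N\alpha(t)|+|l_j-N\beta(t)|\leq C\sqrt N\quad\text{for }t\in I_j.$$
On the shell $U_j=\{t\in I_j\}$ consider the $\R/2\pi\Z$-valued function
$\Theta_j=k_j\theta_1+l_j\theta_2$, and let $E\cap U_j=\{\cos\Theta_j>0\}$. Since
$\Theta_j\circ\sigma=\Theta_j+\pi$, we have $\sigma(E)=S^3\setminus E$ up to a
null set.

The boundary of $E$ is contained in the union of two level sets of each
$\Theta_j$, the $n-1$ tori between the shells, and the two circles $t=0$ and
$t=\frac\pi2$. Each torus has area at most $2\pi^2$. The level sets of $\Theta_j$
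in $U_j$ are congruent to each other. By the coarea formula two of them have
total area $\frac1\pi\int_{U_j}|\grad\Theta_j|$. Moreover
$$|\grad\Theta_j|=\Big(\frac{k_j^2}{\cos^2t}+\frac{l_j^2}{\sin^2t}\Big)^{1/2}
\leq\frac N{|Y|}+C\sqrt N\Big(\frac1{\cos t}+\frac1{\sin t}\Big).$$
The last bracket is integrable on $S^3$. Summation over $j$ gives the estimate.
\end{proof}

We use the regularity theorem for area minimizing boundaries, see
\cite[\S37]{S} and \cite{M}. It says that a set which locally minimizes the
perimeter in a Riemannian manifold of dimension at most $7$ agrees, up to a null
set, with an open set bounded by a smooth embedded minimal hypersurface.

\begin{Pro}\label{existence}
There is an admissible open set $E_N$ of least perimeter whose boundary $M_N$ is
a closed connected embedded minimal surface. The isometry $\sigma$ preserves
$M_N$ and interchanges its two sides.
\end{Pro}
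\begin{proof}
Admissibility is preserved under $L^1$-convergence with bounded perimeter. By
compactness and lower semicontinuity there is a minimizer $E_N$.

Let $B$ be a ball so small that the $2N$ balls $\sigma^j(B)$ have disjoint
closures, and let $E'$ differ from $E_N$ only in a compact subset of $B$. Replace
$E_N$ in $\sigma^j(B)$ by $\sigma^j(E')$ for even $j$, and by the complement of
$\sigma^j(E')$ for odd $j$. The resulting set is admissible, and its perimeter is
$$\Per(E_N)+2N\big(\Per(E';B)-\Per(E_N;B)\big).$$
Hence $E_N$ minimizes the perimeter in $B$, and the regularity theorem applies.
The boundary is not empty because $E_N$ has half the volume of $S^3$. It is
connected because any two closed minimal surfaces in $S^3$ intersect \cite{F}.
The open sets $\sigma(E_N)$ and $S^3\setminus\overline{E_N}$ have smooth
boundaries and agree up to a null set, so they are equal.
\end{proof}

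The quotient $M_N/\Z_{2N}$ is a one-sided surface in the lens space
$S^3/\Z_{2N}$. The minimizer need not be unique, and any choice will do.

\subsection{The area}
Every orbit of the circle action has to cross $M_N$ many times. This gives a
lower bound which matches lemma \ref{upper}.

\begin{Lem}\label{lower}
Let $\varphi\geq0$ be a continuous function on $S^3$ which is invariant under the
circle action. Then
$$\int_{M_N}\varphi\,|\langle\nu,\nu_0\rangle|\,dA\geq N\int_{S^3}\varphi\,d\mu.$$
\end{Lem}
\begin{proof}
The map $M_N\times\R/2\pi\Z\to S^3$, $(x,s)\mapsto s\cdot x$, has Jacobian
$|\langle Y,\nu\rangle|(x)$. For $y\notin M_N$ the points $\sigma^jy$ lie
alternately on the two sides of $M_N$. So each of the $2N$ intervals
$(j\pi/N,(j+1)\pi/N)$, $0\leq j<2N$, contains an $s$ with $s\cdot y\in M_N$, and
$y$ has at least $2N$ preimages. The area formula for the invariant function
$\varphi/|Y|$ gives
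$$2\pi\int_{M_N}\varphi\,|\langle\nu,\nu_0\rangle|\,dA
\geq2N\int_{S^3}\frac{\varphi}{|Y|}\,d\vol=2\pi N\int_{S^3}\varphi\,d\mu.\qedhere$$
\end{proof}

Taking $\varphi=1$ and using lemma \ref{upper} we obtain
\begin{equation}\label{area}
\frac{4\pi N}{p+q}\leq\int_{M_N}|\langle\nu,\nu_0\rangle|\,dA
\leq\Area(M_N)\leq\frac{4\pi N}{p+q}+C\sqrt N.
\end{equation}

\subsection{The limit}
\begin{The}\label{limit}
For every continuous function $\Phi$ on the bundle of unoriented tangent planes
of $S^3$ we have
\begin{equation}\label{varifold}
\lim_{N\to\infty}\frac1N\int_{M_N}\Phi(x,T_xM_N)\,dA=\int_{S^3}\Phi(x,Y_x^\perp)\,d\mu.
\end{equation}
In particular, for $p=q=1$ the surfaces $M_N$ become equidistributed: every
$\varphi\in C^0(S^3)$ satisfies
$$\lim_{N\to\infty}\frac1{\Area(M_N)}\int_{M_N}\varphi\,dA
=\frac1{2\pi^2}\int_{S^3}\varphi\,d\vol.$$
\end{The}
\begin{proof}
Let $\varphi$ be continuous and invariant under the circle action, with
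$0\leq\varphi\leq1$. We apply lemma \ref{lower} to $\varphi$ and to $1-\varphi$.
With \eqref{area} this gives
$$N\int_{S^3}\varphi\,d\mu\leq\int_{M_N}\varphi\,dA
\leq\Area(M_N)-N\int_{S^3}(1-\varphi)\,d\mu
\leq N\int_{S^3}\varphi\,d\mu+C\sqrt N.$$
By linearity
\begin{equation}\label{measure}
\frac1N\int_{M_N}\varphi\,dA\to\int_{S^3}\varphi\,d\mu
\end{equation}
for all invariant continuous $\varphi$. If $\varphi$ is not invariant, its
integral over $M_N$ equals that of its $\Z_{2N}$-average. These averages converge
uniformly to the average over the circle, and $\mu$ is invariant. Thus
\eqref{measure} holds for all continuous $\varphi$.

From \eqref{area} we also get
$$\int_{M_N}\big(1-|\langle\nu,\nu_0\rangle|\big)\,dA\leq C\sqrt N.$$
So for each $\delta>0$ the part of $M_N$ where $T_xM_N$ and $Y_x^\perp$ make an
angle larger than $\delta$ has area $O(\sqrt N)$. As $\Phi$ is bounded and
uniformly continuous,
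$$\frac1N\int_{M_N}|\Phi(x,T_xM_N)-\Phi(x,Y_x^\perp)|\,dA\to0.$$
Now \eqref{varifold} follows from \eqref{measure} with
$\varphi(x)=\Phi(x,Y_x^\perp)$. For $p=q=1$ we have $|Y|=1$, and $\mu$ is a
constant multiple of the volume.
\end{proof}

\section{The Dirac spectrum of $M_N$}
\label{sec:spectrum}
By lemma \ref{equivalent} and theorem \ref{limit}, the Dirac operator of $M_N$
acts on spinor fields of $S^3$ approximately like
$$\cD_\infty\psi=\cD_{Y^\perp}\psi.$$
We compute this operator and construct approximate eigenspinors for it.

\subsection{The Dirac operator of the plane field}
On $\{0<t<\frac\pi2\}$ let $E_1=\partial_{\theta_1}/\cos t$ and
$E_2=\partial_{\theta_2}/\sin t$. Define $\omega(t)\in(0,\frac\pi2)$ by
$\cos\omega=p\cos t/|Y|$ and $\sin\omega=q\sin t/|Y|$. Then
$$e_1=\partial_t,\qquad e_2=-\sin\omega\,E_1+\cos\omega\,E_2,\qquad
e_3=\cos\omega\,E_1+\sin\omega\,E_2=\nu_0$$
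is an orthonormal frame, and $e_1,e_2$ span $Y^\perp$. We orient $S^3$ by this
frame; the Dirac spectrum of a surface does not depend on this choice. The
twisting of the plane field is measured by
$$\tau(t)=\frac{pq}{|Y|^2},$$
whose range on $[0,\frac\pi2]$ is the interval $[q/p,p/q]$.

\begin{Lem}\label{formula}
In a spin frame covering $(e_1,e_2,e_3)$ we have
$$\cD_\infty=\gamma_1\Big(\partial_t+\frac{m'}{2m}-\gamma_3\,e_2\Big)+\tau,
\qquad e_2=\frac{p\cot t\,\partial_{\theta_2}-q\tan t\,\partial_{\theta_1}}{|Y|},$$
where $m$ is the function in \eqref{mu}.
\end{Lem}
\begin{proof}
The fields $\partial_t,E_1,E_2$ are parallel along the $t$-lines, and
$$\nabla_{E_1}\partial_t=-\tan t\,E_1,\qquad\nabla_{E_2}\partial_t=\cot t\,E_2.$$
The fields $e_2,e_3$ are parallel for the flat metric of each torus
$t=\mathrm{const}$. From $\tan\omega=\frac qp\tan t$ we get $\omega'=\tau$.
Therefore
\begin{align*}
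\nabla_{e_1}e_1&=0,&
\langle\nabla_{e_1}e_2,e_3\rangle&=-\tau,\\
\langle\nabla_{e_2}e_1,e_2\rangle&=\cos^2\omega\cot t-\sin^2\omega\tan t=\frac{m'}m,&
\langle\nabla_{e_2}e_2,e_3\rangle&=0,\\
\langle\nabla_{e_2}e_1,e_3\rangle&=\sin\omega\cos\omega\,(\tan t+\cot t)=\tau.
\end{align*}
Inserting this into \eqref{spinconnection} and \eqref{DP} yields
$$\cD_\infty=\gamma_1\Big(\partial_t-\frac\tau2\gamma_2\gamma_3\Big)
+\gamma_2\Big(e_2+\frac{m'}{2m}\gamma_1\gamma_2+\frac\tau2\gamma_1\gamma_3\Big).$$
It remains to use $\gamma_1\gamma_2\gamma_3=-1$,
$\gamma_2\gamma_1\gamma_2=\gamma_1$ and $\gamma_2=-\gamma_1\gamma_3$.
\end{proof}

On a Fourier mode, the first term in lemma \ref{formula} is the Dirac operator of
a surface in a magnetic field. As in the work of Aharonov and Casher \cite{AC} it
has zero modes, and these concentrate when the frequency grows. On such a mode
$\cD_\infty$ is just multiplication by $\tau$. We write $\|\cdot\|_\mu$ for the
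norm of $L^2(\mu)$.

\begin{Pro}\label{modes}
Let $t_*\in(0,\frac\pi2)$, $\tau_*=\tau(t_*)$ and $\delta>0$. There is an
infinite dimensional space of smooth spinor fields on $S^3$ whose nonzero
elements satisfy
\begin{equation}\label{quasi}
\|\cD_\infty\psi-\tau_*\psi\|_\mu<\delta\|\psi\|_\mu.
\end{equation}
\end{Pro}
\begin{proof}
The spin frame covering $(e_1,e_2,e_3)$ may change sign along the $\theta_1$- and
$\theta_2$-circles. So there is a coset $\Lambda$ of $\Z^2$ in
$\frac12\Z^2$ such that $e^{i(k\theta_1+l\theta_2)}\chi$ defines a spinor field
on $\{0<t<\frac\pi2\}$ for all $(k,l)\in\Lambda$ and $\chi\in\C^2$. Fix a unit
vector $\chi$ with $\gamma_3\chi=-i\chi$. For a smooth function $h$ with compact
support in $(0,\frac\pi2)$,
$$\psi=m(t)^{-1/2}\,h(t)\,e^{i(k\theta_1+l\theta_2)}\chi$$
is a smooth spinor field on $S^3$ with $\|\psi\|_\mu^2=4\pi\int|h|^2dt$. By lemma
\ref{formula},
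\begin{equation}\label{onmode}
\cD_\infty\psi=m^{-1/2}e^{i(k\theta_1+l\theta_2)}
\big((h'-Wh)\gamma_1\chi+\tau h\chi\big),
\qquad W=\frac{pl\cot t-qk\tan t}{|Y|}.
\end{equation}

Choose pairwise distinct points $(k_n,l_n)\in\Lambda$, $n\geq1$, at bounded
distance from $n(p\cos^2t_*,q\sin^2t_*)$. On compact subsets of $(0,\frac\pi2)$
the corresponding functions $W_n$ satisfy
$$W_n=nW_*+O(1),\qquad
W_*(t)=\frac{pq\,(\sin^2t_*-\sin^2t)}{|Y|\sin t\cos t}.$$
The function $G(t)=\int_{t_*}^tW_*$ vanishes at $t_*$ and is negative elsewhere.
Let $\eta$ be a cut-off function with compact support in $(0,\frac\pi2)$ which
equals $1$ near $t_*$, and put
$$u_n(t)=\exp\int_{t_*}^tW_n,\qquad h_n=\eta u_n.$$
Let $\psi_n$ be the spinor field given by $h_n$ and $(k_n,l_n)$. We have
$h_n'-W_nh_n=\eta'u_n$, so \eqref{onmode} gives
$$\frac{\|\cD_\infty\psi_n-\tau_*\psi_n\|_\mu^2}{\|\psi_n\|_\mu^2}
\leq\frac{2\int\big(\eta'^2+(\tau-\tau_*)^2\eta^2\big)u_n^2\,dt}{\int\eta^2u_n^2\,dt}.$$
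On the support of $\eta$ the quotient $u_n/e^{nG}$ lies between two positive
constants independent of $n$. Hence the restriction of the measure
$u_n^2\,dt/\int\eta^2u_n^2\,dt$ to this support converges to the unit mass at
$t_*$. The bracket in the numerator is continuous and vanishes at $t_*$, so the
right hand side tends to $0$.

Thus $\psi_n$ satisfies \eqref{quasi} for all large $n$. The $\psi_n$ belong to
different Fourier modes. They are therefore mutually orthogonal, and by
\eqref{onmode} so are the $\cD_\infty\psi_n-\tau_*\psi_n$. Hence \eqref{quasi}
holds on the span of the $\psi_n$ with $n$ large.
\end{proof}

\subsection{Small eigenvalues}
\begin{The}\label{spectrum}
Let $I$ be an open interval which meets $[q/p,p/q]$. Then the number of Dirac
eigenvalues of $M_N$ in $I$ tends to infinity as $N\to\infty$.
\end{The}
\begin{proof}
Choose $t_*\in(0,\frac\pi2)$ and $\delta>0$ with
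$(\tau_*-\delta,\tau_*+\delta)\subset I$. Given $r$, let $\mathcal E$ be an
$r$-dimensional subspace of the space in proposition \ref{modes}. For
$\psi\in\mathcal E$ we apply theorem \ref{limit} to the continuous function
$$\Phi(x,P)=\delta^2|\psi(x)|^2-|\cD_P\psi-\tau_*\psi(x)|^2.$$
It shows that the hermitian forms
$$\psi\mapsto\frac1N\int_{M_N}\big(\delta^2|\psi|^2-|\cD\psi-\tau_*\psi|^2\big)\,dA$$
on $\mathcal E$ converge to
$\delta^2\|\psi\|_\mu^2-\|\cD_\infty\psi-\tau_*\psi\|_\mu^2$. The limit is
positive definite and $\mathcal E$ is finite dimensional, so these forms are
positive definite for large $N$. Then $\mathcal E$ restricts to an
$r$-dimensional space of sections of $V\to M_N$ whose nonzero elements satisfy
$\|\cD\psi-\tau_*\psi\|<\delta\|\psi\|$. By the min-max principle the
self-adjoint operator $\cD$ has at least $r$ eigenvalues in
$(\tau_*-\delta,\tau_*+\delta)$. By lemma \ref{equivalent} so has $D$.
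\end{proof}

Already $(p,q)=(3,1)$ contradicts the Dirac version of Yau's conjecture. The
intervals $[1/p,p]$, $p$ odd, exhaust $(0,\infty)$, and the spectrum of $D$ is
symmetric. Hence we obtain

\begin{The}\label{main}
For every non-empty open interval $I\subset\R$ and every integer $r$ there is a
closed connected embedded minimal surface in the round $S^3$ whose Dirac
operator, for the induced spin structure, has at least $r$ eigenvalues in $I$.
In particular, the infimum of the first eigenvalue of $D^2$ over all such
surfaces is $0$.
\end{The}

\begin{Rem}
By \cite{HMZ} the infimum is not attained.
\end{Rem}

\begin{Rem}
We do not determine the genus or the first Laplace eigenvalue of $M_N$. Zhao
\cite[Problem 1.6]{Z} asks whether $\lambda_1=2$ implies the Dirac estimate for
embedded surfaces. By theorem \ref{main}, either the answer is negative or Yau's
conjecture is false.
\end{Rem}

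\section{The associated family and the number of small eigenvalues}
\label{sec:family}
Let $M\subset S^3$ be any closed connected embedded minimal surface of genus
$g\geq1$. In this section embeddedness is used only through the strict form
\begin{equation}\label{choiwang}
\lambda_1>1
\end{equation}
of the Choi--Wang estimate for the first positive Laplace eigenvalue, see
\cite{BB} or \cite[Theorem 5.1]{B2}. The idea of applying \eqref{choiwang} in
both frames of Killing spinors and averaging is due to Zhao \cite{Z}. He uses it
on the polar surface of a torus, which is unbranched only in genus one. We work
on $M$ itself, where the umbilics cause no difficulty.

Let $\cK_\pm$ be the two-dimensional space of $\nabla^{\pm1}$-parallel sections
of $V$. A section which is parallel for both connections is annihilated by
$\gamma(X)$ for all $X\in TM$ and thus vanishes. So $\cK=\cK_+\oplus\cK_-$ has
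dimension $4$. By \eqref{parallel} we have $\cD f=\pm f$ on $\cK_\pm$. We write
$\|\cdot\|$ for the $L^2$-norm on $M$.

\begin{Pro}\label{inequality}
Every section $f=a+b$ of $V=S^{-1}\oplus S$ satisfies
$$F(f):=\|\dbar a-Q^*b\|^2+\|\cD b\|^2-\|b\|^2\geq0,$$
with equality if and only if $f\in\cK$.
\end{Pro}
\begin{proof}
For a complex function $u$ on $M$ the difference $(|Z(u)|^2-|du|^2)\,dA$ is a
constant multiple of the exact form $du\wedge d\bar u$. Applying this to the
coefficients of $f$ in a $\nabla^{\pm1}$-parallel unitary frame we get
$\|\nabla^{\pm1}f\|^2=\int_M|\nabla^{\pm1}_Zf|^2$. Averaging \eqref{01part} over
$\zeta=\pm1$ therefore gives
\begin{equation}\label{average}
F(f)=\tfrac12\big(\|\nabla^{1}f\|^2+\|\nabla^{-1}f\|^2\big)-\|f\|^2
=\|\nabla f\|^2-\tfrac12\|f\|^2.
\end{equation}
For $f_0\in\cK_\pm$ we have $\nabla_Xf_0=\mp\frac12\gamma(X)f_0$. As $\cD$ is
self-adjoint,
$$\int_M\langle\nabla f_0,\nabla f\rangle
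=\pm\frac12\int_M\langle f_0,\cD f\rangle=\frac12\int_M\langle f_0,f\rangle$$
for all $f$. By \eqref{average}, $F(f)$ does not change if an element of $\cK$ is
added to $f$. We may thus assume that $f$ is $L^2$-orthogonal to $\cK$. Then its
coefficients in both parallel frames have mean value zero. Hence
$\|\nabla^{\pm1}f\|^2\geq\lambda_1\|f\|^2$ and
$F(f)\geq(\lambda_1-1)\|f\|^2$, and the assertion follows from \eqref{choiwang}.
\end{proof}

\begin{Lem}\label{injective}
An element $f=a+b$ of $\cK$ vanishes if $a=0$ or $b=0$.
\end{Lem}
\begin{proof}
By \eqref{parallel} all elements of $\cK$ satisfy $\dbar a=Q^*b$. If $a=0$, then
$b$ vanishes away from the umbilics, so $f=0$. The operator $\cD$ maps $\cK$
bijectively to itself and interchanges $S^{-1}$ and $S$. If $b=0$, the first case
applies to $\cD f$.
\end{proof}

\begin{The}\label{count}
The Dirac operator of a closed connected embedded minimal surface of genus
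$g\geq1$ in $S^3$ has at most $2g+2$ eigenvalues in $(0,1]$ and at most $2g-2$
eigenvalues in $(0,1)$.
\end{The}
\begin{proof}
A holomorphic section $a$ of $S^{-1}$ satisfies $F(a)=0$, so it vanishes by
proposition \ref{inequality} and lemma \ref{injective}. As $\deg S^{-1}=1-g$, the
Riemann--Roch theorem shows that the image of
$\dbar\colon\Gamma(S^{-1})\to\Gamma(\bar KS^{-1})$ has codimension $2g-2$.

Let $\mathcal E\subset\Gamma(S)$ be spanned by the eigensections of $\cD^2$ with
eigenvalue at most $1$. The sections $b\in\mathcal E$ for which $Q^*b$ lies in
the image of $\dbar$ form a subspace of codimension at most $2g-2$. For such a
$b$ choose $a$ with $\dbar a=Q^*b$. Then
$$F(a+b)=\|\cD b\|^2-\|b\|^2\leq0,$$
so $a+b\in\cK$. Hence the subspace has dimension at most $4$, and
$\dim\mathcal E\leq2g+2$. By lemma \ref{injective} the $S$-components of $\cK$
form a four-dimensional subspace of $\mathcal E$, on which $\cD^2=1$.

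Finally, $\cD$ interchanges $S^{-1}$ and $S$. So for $\lambda>0$ the multiplicity
of $\lambda$ as an eigenvalue of $\cD$ equals that of $\lambda^2$ as an
eigenvalue of $\cD^2$ on $\Gamma(S)$. Both bounds now follow from lemma
\ref{equivalent}.
\end{proof}

For $g=1$ the theorem gives back the Dirac version of Yau's conjecture. Theorem
\ref{main} shows that the bound $2g-2$ cannot be replaced by one which is
independent of the genus.

The monodromy of the associated family is trivial at $\zeta=\pm1$. In \cite{He}
this is the reason why the DPW potential constructed there for Lawson's surface
does not extend to the whole unit circle. For embedded surfaces the monodromy is
trivial nowhere else.

\begin{The}\label{sym}
Let $M\subset S^3$ be a closed connected embedded minimal surface of genus
$g\geq1$, and let $\zeta\in\C^*$. Then $\nabla^\zeta$ has a nonzero parallel
section if and only if $\zeta=\pm1$.
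\end{The}
\begin{proof}
Let $f=a+b\neq0$ be $\nabla^\zeta$-parallel. By \eqref{parallel} we have
$\dbar a=Q^*b$ and $\cD^2b=b$, so $F(f)=0$. Proposition \ref{inequality} gives
$f=f_++f_-$ with $f_\pm=a_\pm+b_\pm\in\cK_\pm$. From $\cD b_\pm=\pm a_\pm$ and
$\cD b=\zeta a$ we get
$$(1-\zeta)a_+-(1+\zeta)a_-=0.$$
By lemma \ref{injective} this implies $(1-\zeta)f_+-(1+\zeta)f_-=0$. The sum
$\cK_+\oplus\cK_-$ is direct and $f\neq0$, so $\zeta=\pm1$. The converse holds
because $\nabla^{\pm1}$ are trivial.
\end{proof}

\end{document}
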